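\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\mult}{\mathbf{m}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}

\newtheorem{thm}{Theorem}[section]
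\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\title{Multiplicities of Serre weights and Schubert singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rbar$ be an $n$-dimensional mod $p$ Galois representation occurring in tame level one on a definite unitary group. Assume that $\rbar$ has adequate image and is tame and sufficiently generic above $p$.
We compute the multiplicity, in the Hecke eigenspace of $\rbar$, of every Serre weight in twice the Fontaine--Laffaille range.
It is the number of generators of the Hodge-graded intersection cohomology module of an affine Schubert variety, at a point given by the restriction of $\rbar$ to inertia.
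MacMahon's plane partition numbers occur in this way.
Consequently mod $p$ multiplicity one fails for every such $\rbar$ once $n\geq 5$, and the largest multiplicity is at least exponential in $n^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F/F^+$ be a CM extension which is unramified at all finite places, and let $p$ be a prime, unramified in $F^+$, above which all places split in $F$.
Let $\rbar:G_F\to\GL_n(\F)$ be a mod $p$ Galois representation which is automorphic for the definite unitary group of rank $n$.
Write $\pi$ for the Hecke eigenspace of $\rbar$ in the mod $p$ automorphic forms of infinite level at $p$ and hyperspecial level elsewhere (see \S\ref{sec:global}).
The weight part of Serre's conjecture asks which irreducible representations of $K=\prod_{v|p}\GL_n(\cO_v)$ occur in the socle of $\pi$.
When $\rbar$ is tame and sufficiently generic above $p$, the answer is Herzig's set $W^?$ (\cite{Her,MLM}).
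To know the socle, one must also know how often each weight occurs.

In small rank each generic weight occurs once, and much more is true.
For $\GL_2$, multiplicity one holds for lattices with irreducible cosocle in tame types (\cite{EGS}, extending the method of \cite{Dia}) and at full congruence level (\cite{LMS,HW,Le}).
These theorems underlie the computation of the Gelfand--Kirillov dimension in \cite{BHHMS}.
For $\GL_3$, multiplicity one for such lattices is proved in \cite{LLLM}, and the invariants at full congruence level are described in \cite{LLM}.
For general $n$ the method of \cite{Dia} applies to a weight whose patched module has regular support, such as an obvious weight.
We know of no earlier computation for $n\geq 4$ at a generic point where this support is singular.

We show that in higher rank the multiplicities are invariants of Schubert singularities.
For a point $y$ of a complex variety $X$, put
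\[
g(X,y)=\dim_{\bC}\ \mathcal{H}^0\big(\gr^F\mathrm{DR}(\IC_X)\big)\otimes\bC(y),
\]
where $F$ is the Hodge filtration of \cite{Sai}.
All the singularities that we meet have a small resolution $f:Z\to X$. If $d=\dim X$, the definition then reads
\begin{equation}\label{eqn:small}
g(X,y)=\sum_{i\geq0}\dim_{\bC}\ (R^if_*\Omega_Z^{d-i})\otimes\bC(y).
\end{equation}
The $p$-alcove of a generic Serre weight $\sigma$ determines an affine Schubert variety $X_w$.
The weight $\sigma$ and the restriction of $\rbar$ to inertia together determine a point $y$ of the affine flag variety, and $\sigma\in W^?$ exactly when $y\in X_w$ (see \S\ref{sec:notation}).
We call $\sigma=F(\lambda)$ \emph{small} if $\lambda_{j,1}-\lambda_{j,n}+n-1<2p$ in every embedding $j$.
Our main result is the following (cf.~Theorem \ref{thm:main}).

\begin{thm}\label{thm:intro}
Suppose that $\pi\neq0$, that $\rbar(G_{F(\zeta_p)})$ is adequate, and that $\rbar$ is tame and sufficiently generic at the places above $p$.
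Then every small weight $\sigma\in W^?$ satisfies
\[
\dim_\F\Hom_K(\sigma,\pi)=g(X_w,y).
\]
\end{thm}

In particular this multiplicity depends only on the restriction of $\rbar$ to the inertia groups above $p$.
The term $i=0$ of (\ref{eqn:small}) is the Cohen--Macaulay type of $X_w$ at $y$, so the multiplicity exceeds one at every non-Gorenstein point.
Let
\[
\PP(r,s,t)=\prod_{a=1}^r\prod_{b=1}^s\frac{a+b+t-1}{a+b-1}
\]
be the number of plane partitions in an $r\times s\times t$ box.

\begin{corr}\label{corr:intro}
Let $\rbar$ be any representation as in Theorem \ref{thm:intro}.
For all $r,s,t\geq1$ with $2r+2s+t\leq n$, some Serre weight occurs exactly $\PP(r,s,t)$ times in the $K$-socle of $\pi$.
If $n\geq5$, each of $1,2,\dots,n-3$ is the multiplicity of some weight, and some weight has multiplicity at least $(3/2)^{\lfloor n/5\rfloor^2[F^+:\Q]}$.
\end{corr}

For example, let $n=5$ and $F_v^+=\Q_p$. Suppose that inertia at $v$ acts through the powers $\mu_1>\dots>\mu_5>\mu_1-p$ of the cyclotomic character.
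Take the weight $F(\lambda)$ at $v$, where
\[
\lambda+(4,3,2,1,0)=(\mu_3+p,\ \mu_1,\ \mu_4,\ \mu_5,\ \mu_2-p),
\]
and take predicted weights of the lowest alcove at the other places.
The singularity is the cone of $2\times3$ matrices of rank at most one, and the multiplicity is $2$.

\begin{remark}
A repeated weight in the socle gives a repeated character in the pro-$p$ Iwahori invariants. It also gives a noncyclic patched module for every lattice with that cosocle.
So the multiplicity one theorems recalled above have no analogue for $n\geq5$, however generic $\rbar$ is.
The familiar failures of multiplicity one for $\GL_2$ have other causes, namely nongeneric behaviour at $p$ (\cite{Wie}) or ramification of the group away from $p$ (\cite{Man}).
\end{remark}

\begin{remark}
Genericity is meant in the sense of \cite{MLM}, and involves a polynomial which is not explicit.
We do not compute the multiplicities of weights which are not small.
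There are none in $W^?$ for $n\leq3$. For $n=4$ they fill one of the six restricted alcoves in each embedding.
\end{remark}

The proof identifies the patched module of $\sigma$ itself.
Near a tame point, the component of the Emerton--Gee stack attached to a small weight is smoothly equivalent to the conormal variety of a Grassmannian Schubert variety.
We show that the patched module lives on this component alone, and that the component carries only one self-dual Cohen--Macaulay module of rank one.
The graded Hodge module is such a module, so the two agree.

Two of the ideas are borrowed.
The use of self-duality and class groups to identify a patched module is due to Manning \cite{Man}.
The computation of Breuil--M\'ezard cycles by equivariant localization, and their interpretation as characteristic cycles, are due to Feng and Le Hung \cite{FL}. Lemma \ref{lem:loc} and Proposition \ref{prop:cycle} follow their method.
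We also mention that rank one sheaves on these conormal varieties, and their relation to plane partitions, are studied in \cite{KZ}. Non-Gorenstein points affect the multiplicities of finite slope eigenforms in characteristic zero in \cite{HHS}.

The paper is organized as follows.
Section \ref{sec:conormal} contains the geometry of conormal varieties, including the uniqueness statement.
In Section \ref{sec:model} we find these varieties inside the local models of \cite{MLM}.
Section \ref{sec:local} determines the modules of small weights for any self-dual minimal patching functor.
In Section \ref{sec:global} we construct such a functor and deduce the results above.

\subsection{Notation}\label{sec:notation}

Our normalizations of types, weights and Hecke operators are those of \cite[\S2 and \S9.1]{MLM}.
Let $n\geq2$, let $\F$ be a large finite field of characteristic $p$ with algebraic closure $k$, and let $\cO=W(\F)$.
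Let $\cJ$ be the set of homomorphisms $\cO_{F^+}\otimes\Z_p\to\cO$.
We choose a place of $F$ over each $v|p$ and write $\rhobar$ for the collection of restrictions of $\rbar$ to these places. It is always assumed tame.
Sections \ref{sec:model} and \ref{sec:local} are local, and apply to any finite product of unramified extensions of $\Q_p$.

Let $T$ be the diagonal torus of $\GL_n^\cJ$, with positive roots $\Phi^+$, Weyl group $W$ and longest element $w_0$.
Put $\eta=(n-1,\dots,0)_{j\in\cJ}$ and $\tW=X^*(T)\rtimes W$, and let $W_a\subset\tW$ be the affine Weyl group.
For $y=t_\nu u\in\tW$, put $\sgn(y)=\sgn(u)$ and $y\cdot\lambda=p\nu+u(\lambda+\eta)-\eta$.
Let $A_0$ be the dominant base alcove.
An element $w\in\tW$ is \emph{dominant} if $w(A_0)$ is.
It is \emph{restricted} if moreover the simple coroots are less than $1$ on $w(A_0)$.
A restricted element is \emph{small} if all coroots are less than $2$ on $w(A_0)$.
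The order $\uparrow$ on $\tW$ is invariant under left translations and has finite intervals.

Every $x\in\tW$ can be written $x=t_\omega w$ with $w$ restricted, uniquely up to central translations.
When $\omega-\eta$ is in the lowest $p$-alcove we put
\[
\sigma(x)=F\big(\varphi^{-1}(w)\cdot(\omega-\eta)\big),
\]
where $\varphi$ is the Frobenius permutation of the embeddings.
This is the weight $F_{(w,\omega)}$ of \cite{MLM}. It is small if and only if $w$ is.
A tame inertial type $\tau(s,\mu)$ with $\mu-\eta$ in the lowest $p$-alcove has an associated element $t_\mu s\in\tW$ and a Deligne--Lusztig representation $\sigma(\tau)=R_s(\mu)$.
We fix such a presentation of the restriction of $\rhobar$ to inertia, and call the associated element $z=t_{\mu_{\rhobar}}s_{\rhobar}$.

A statement holds for \emph{sufficiently generic} $\rhobar$ if it holds whenever $P(\mu_{\rhobar,j})\not\equiv0\pmod p$ for all $j$. Here $P\in\Z[X_1,\dots,X_n]$ is a nonzero polynomial depending only on $n$ and $\#\cJ$.
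We only use elements of $zW_a$ which lie in $z\Sigma$, for a finite set $\Sigma\subset W_a$ independent of $p$ and $\rhobar$. We call these elements \emph{bounded}.
The set $\Sigma$ is enlarged finitely many times, and $P$ is chosen last.
We may thus assume that $p$ is large, and that the types and weights attached to bounded elements satisfy the genericity hypotheses of the results we quote.
From now on $\rhobar$ is sufficiently generic.

Let $\Fl=L\GL_n^\cJ/I$ be the affine flag variety, where $I$ consists of the loops which are lower triangular modulo the variable $v$.
We identify $t_\nu u$ with the $T$-fixed point $v^\nu uI$.
This is the transpose of the convention of \cite{MLM}.
For $w$ dominant, $X_w$ denotes the closure of $Iw_0wI/I$, which is also the closure of the $L^+\GL_n^\cJ$-orbit of $w$.
Its fixed points $y$ satisfy $y\uparrow w$, by \cite[\S4.1]{LLL}.
By \cite[Proposition 2.6.2]{MLM},
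\begin{equation}\label{eqn:weights}
W^?=\{\sigma(t_\omega w):\ w\text{ restricted},\ t_{-\omega}z\in X_w\}.
\end{equation}
The point $y$ in Theorem \ref{thm:intro} is $t_{-\omega}z$.

\section{Conormal varieties}\label{sec:conormal}

In this section we prove that a self-dual Cohen--Macaulay module of rank one on a Grassmannian conormal variety is unique, and we count its generators in the determinantal case.
We work over $\bC$ and with a single embedding unless stated otherwise.

If $X$ is closed in a smooth variety $U$, let $\cG_X$ be the coherent sheaf on $T^*U$ defined by $\gr^F$ of the right $\mathcal{D}$-module $\IC_X$.
Its restriction to the zero section is $\mathcal{H}^0(\gr^F\mathrm{DR}(\IC_X))$.
So $g(X,y)$ is the minimal number of generators of $\cG_X$ at $(y,0)$.
This number is unchanged by smooth pullback and is multiplicative in products.
Formula (\ref{eqn:small}) is the compatibility of $\gr^F\mathrm{DR}$ with projective pushforward.
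We write $\chi_y(X)$ for the Euler characteristic of the stalk of $\IC_X$ at $y$, normalized to be $1$ at smooth points.

Let $\beta$ be the product of the positive roots.
If $T$ acts on a variety $C$ with finitely many fixed points, the localization theorem gives a unique expression
\[
[C]=\sum_y\mult_y(C)\,\beta^{-1}[y]
\]
in the localized equivariant Chow group.
The coefficient $\mult_y(C)$ depends only on a $T$-stable neighbourhood of $y$.
At a smooth point it is $\beta$ divided by the product of the tangent weights, and so it is nonzero.
We extend $\mult_y$ linearly to cycles.

Let $V=\bC^n$, let $E\subset V$ be a proper nonzero coordinate subspace, and let $Q\subset\GL(V)$ be its stabilizer.
The nilradical of $\operatorname{Lie}Q$ is $\fn=\Hom(V/E,E)$.
Let $\cB$ be the flag variety of $V$, of dimension $N=n(n-1)/2$.
We index its fixed points by $u\in W$, so that the tangent weights at $u$ are $u\Phi^+$.
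The moment map of $Q$ on $T^*\cB$ has zero locus
\begin{equation}\label{eqn:moment}
\mathcal{Z}=\{(V_\bullet,\xi)\in\cB\times\fn:\ \xi\text{ preserves }V_\bullet\},
\end{equation}
which is the union of the conormal bundles of the $Q$-orbits.
Let $S$ be the closure of a $Q$-orbit in $\cB$, and let $\Lambda_S$ be the closure of the conormal bundle of this orbit.
The $Q$-orbits on $\cB$ correspond to the Borel orbits on $Q\backslash\GL(V)$.
So $S$ is smoothly equivalent to a Schubert variety in a Grassmannian.

\begin{prop}\label{prop:known}
\begin{enumerate}
\item The sheaf $\cG_S$ is a maximal Cohen--Macaulay sheaf of rank one on $\Lambda_S$. Over an open cell of $\cB$ it is isomorphic to its dual $\mathcal{H}om(\cG_S,\omega_{\Lambda_S})$.
\item For $u\in W$ we have $\mult_{(u,0)}(\Lambda_S)=(-1)^{\operatorname{codim}S}\sgn(u)\,\chi_u(S)$.
\end{enumerate}
\end{prop}
\begin{proof}
The graded module of a Hodge module is Cohen--Macaulay, and its formation commutes with duality, up to a line bundle from $\cB$ and the action of $-1$ on the cotangent fibres (\cite[\S2.4 and Lemme 5.1.13]{Sai}).
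The line bundle is trivial on an open cell, and a graded module is invariant under $-1$.
Since $\IC_S$ is polarizable, $\cG_S$ is self-dual.
Its cycle is the characteristic cycle of $\IC_S$, which is $[\Lambda_S]$ by the theorem of Bressler, Finkelberg and Lunts \cite{BFL}.
This proves (1). It also shows that $\chi_u(S)$ is the local Euler obstruction of $S$ at $u$.
With the Euler obstruction in place of $\chi_u(S)$, part (2) is Rossmann's formula (\cite{Ros}; see also \cite{AMSS}).
\end{proof}

\begin{lem}\label{lem:R1}
The variety $\Lambda_S$ is smooth in codimension one.
\end{lem}
\begin{proof}
The stabilizer in $Q$ of a $T$-fixed flag acts on $\Hom(V/E,E)$ through a Borel subgroup of $\GL(E)\times\GL(V/E)$.
By row and column reduction, every $Q$-orbit in $\mathcal{Z}$ contains a point $q=(V_\bullet,\xi)$ with $V_\bullet$ fixed by $T$ and $\xi$ a partial permutation matrix.
In particular there are finitely many orbits.
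It therefore suffices to prove smoothness at such a point $q\in\Lambda_S$ whose orbit $O$ has dimension $N-1$.
We may assume that $V_\bullet$ is not in the open orbit of $S$.
The conormal bundle $L$ of the orbit of $V_\bullet$ is then a smooth Lagrangian which contains $O$ and is not contained in $\Lambda_S$.

Let $T_\xi\subset T$ be the stabilizer of $\xi$. It is defined by the equations $t_a=t_b$ for the nonzero entries $(a,b)$ of $\xi$.
These pairs are disjoint, so $\fn^{T_\xi}$ is spanned by the corresponding matrix units, and hence equals $[\operatorname{Lie}T,\xi]$.
The line $T_qL/T_qO$ is a subquotient of $\fn/[\operatorname{Lie}T,\xi]$. Thus $T_\xi$ acts on it by a nontrivial character $\gamma$.
It follows that $T_\xi$ acts on the symplectic plane $(T_qO)^\perp/T_qO$ by $\gamma$ and $\gamma^{-1}$.

The differential of the moment map at $q$ has rank $N-1$ and kernel $(T_qO)^\perp$.
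So $N-1$ of its components cut out, near $q$, a smooth variety $D\supset\mathcal{Z}$ of dimension $N+1$ with $T_qD=(T_qO)^\perp$.
Choose $h\in\operatorname{Lie}T_\xi$ with $d\gamma(h)\neq0$.
The Hamiltonian of $h$ vanishes on $\mathcal{Z}$ and has a critical point at $q$.
Up to a scalar, its quadratic part is $a\mapsto\langle ha,a\rangle$ for the symplectic form. This is nonzero on $(T_qO)^\perp$ by the previous paragraph.
The Hamiltonian therefore defines a hypersurface of $D$ which has multiplicity two at $q$.
Both $\Lambda_S$ and $L$ are components of this hypersurface through $q$.
Hence $\Lambda_S$ is a hypersurface of multiplicity one at $q$, and so is smooth there.
\end{proof}

We now allow $S$ to be a product over $\cJ$ of varieties as above. Proposition \ref{prop:known} and Lemma \ref{lem:R1} pass to products.
For a fixed point $u\in S$, let $U_u$ be the $T$-stable open cell of $\cB^\cJ$ centred at $u$, and put $\Lambda=\Lambda_S\cap T^*U_u$.

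There are finitely many pairs $(S,u)$, so we may spread out.
For large $p$, the corresponding conormal variety $\Lambda_k$ over $k$ is smooth in codimension one and has the same value of $\mult_{(u,0)}$.
It carries a maximal Cohen--Macaulay sheaf $\cG_k$ of rank one which needs exactly $g(S,u)$ generators at $(u,0)$. On the smooth locus, the square of $\cG_k$ is the canonical bundle.

\begin{prop}\label{prop:unique}
Let $p$ be large, and let $B$ be a power series ring over the completed local ring of $\Lambda_k$ at $(u,0)$.
Let $M$ be a maximal Cohen--Macaulay $B$-module of rank one with $M\cong\Hom_B(M,\omega_B)$.
Then $M\cong\cG_k\otimes B$. In particular, the minimal number of generators of $M$ is $g(S,u)$.
\end{prop}
\begin{proof}
We work over $k$.
Let $j:\Lambda^{\mathrm{sm}}\to\Lambda_k$ be the smooth locus.
The morphism $\Spec B\to\Lambda_k$ is regular, so the preimage $\mathcal{U}$ of $\Lambda^{\mathrm{sm}}$ is the regular locus of $\Spec B$. Its complement has codimension at least two.
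Both modules are therefore the modules of sections of their restrictions to $\mathcal{U}$.
These restrictions are line bundles whose square is $\omega_B|_{\mathcal{U}}$.
By the Kummer sequence it suffices to prove that $H^1(\mathcal{U},\Z/2)=0$.

Smooth base change extends to regular morphisms by Popescu's theorem, and $B$ is strictly henselian.
Hence $H^1(\mathcal{U},\Z/2)$ is the stalk of $R^1j_*\Z/2$ at $(u,0)$.
A cocharacter of $T\times\mathbf{G}_m$ contracts $\Lambda_k$ to this point, and $Rj_*\Z/2$ is equivariant.
By the contraction lemma \cite{Spr}, the stalk is $H^1(\Lambda^{\mathrm{sm}},\Z/2)$.

Recall that a birational morphism of smooth varieties induces an injection on $H^1(-,\Z/2)$.
Let $S'$ be the smooth locus of $S\cap U_u$.
Its conormal bundle is dense and open in $\Lambda^{\mathrm{sm}}$, so it suffices to show that $H^1(S',\Z/2)=0$.
Let $f:Z\to S$ be Zelevinsky's small resolution \cite{Zel}. It is projective and $T$-equivariant, with finitely many fixed points.
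Since $S$ is normal and $f$ is small, the complement of $f^{-1}(S')$ in $f^{-1}(U_u)$ has codimension at least two.
By purity,
\[
H^1(S',\Z/2)\subset H^1(f^{-1}(S'),\Z/2)=H^1(f^{-1}(U_u),\Z/2).
\]
Choose a generic cocharacter of $T$ for which $U_u$ is the attracting set of $u$.
Then $f^{-1}(U_u)$ is a dense union of Bia{\l}ynicki-Birula cells of $Z$.
It contains the open cell, which is an affine space, and so its $H^1$ vanishes.
\end{proof}

We end with a computation over $\bC$. The Hodge filtration in this case is also studied in \cite{PR}.

\begin{prop}\label{prop:det}
Let $r,s,t\geq1$, and let $X$ be the variety of $(r+s)\times(r+s+t)$ matrices of rank at most $r$.
Then $g(X,0)=\PP(r,s,t)$.
\end{prop}
\begin{proof}
Write $X\subset\Hom(V_1,V_2)$ with $\dim V_1=r+s$ and $\dim V_2=r+s+t$.
It is open in a Grassmannian Schubert variety, so $\cG_X$ is maximal Cohen--Macaulay on the conormal variety $\Lambda_X$.
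Consider the quadruples $(D_1,D_2,A,A')$, where $D_1\subset V_1$ has dimension $s$, $D_2\subset V_2$ has dimension $r$, and
\[
A\in\Hom(V_1/D_1,D_2),\qquad A'\in\Hom(V_2/D_2,D_1).
\]
They form a vector bundle over a product of Grassmannians, which maps onto $\Lambda_X$.
The open set where $A$ is invertible maps isomorphically onto the conormal bundle $\Lambda^1$ of the locus $X^1$ of rank $r$.
On the complementary divisor all fibres have positive dimension. Indeed $D_2$ can move between $\operatorname{im}A$ and $\ker A'$, which have dimensions at most $r-1$ and at least $r+t$.
Thus $\Lambda_X\setminus\Lambda^1$ has codimension at least two, and $\Gamma(\Lambda_X,\cG_X)=\Gamma(\Lambda^1,\cG_X)$.

On $\Lambda^1$ the sheaf $\cG_X$ is the pullback of $\omega_{X^1}$.
Put $\delta_i=\det(V_i/D_i)$. Then $\delta_1\cong\delta_2^{-1}$ on $X^1$, and the projection to the Grassmannians gives
\[
\omega_{X^1}\cong\delta_1^{-r-s}\,\delta_2^{-r-s-t}\,(\delta_1\delta_2)^r\cong\delta_1^t.
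\]
For a decreasing sequence $a$, let $a^*$ be the reverse of $-a$, and let $\mathbf{S}_a$ denote the Schur functor.
The Cauchy formula on the fibres and the Borel--Weil theorem give, for $i\geq0$,
\[
\Gamma(\Lambda^1,\delta_1^i)=\bigoplus_{a,b}\ \mathbf{S}_{(a+(i^r),\,b^*)}V_1\otimes\mathbf{S}_{(b,\,0^t,\,a^*)}V_2.
\]
Here $a\in\Z^r$ and $b\in\Z_{\geq0}^s$ are decreasing, and a term occurs when both of its weights are dominant.
As $t\geq1$, this happens exactly when $a_r\geq0$. The index set is therefore independent of $i$.
The term $(a,b)$ has degree $|a|+|b|$ in $(A,A')$.

For $i=0$ the highest weight vectors are monomials in minors of $A$ and $A'$.
Multiplying them by a highest weight vector of the term $(0,0)$ for $i=t$ gives a highest weight vector in every term for $i=t$.
Hence $\Gamma(\Lambda_X,\cG_X)$ is generated by its part of degree zero, which is $\mathbf{S}_{(t^r,0^s)}V_1$.
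By Weyl's formula this has dimension $\PP(r,s,t)$.
\end{proof}

\section{Components of the local model}\label{sec:model}

In this section we describe the components attached to small weights, and compare their equivariant multiplicities with modular characters.

For $y\in\tW$, let $\ell_y$ and $\zeta_y$ be the characters of the simple $G_1T$-module and of the baby Verma module of highest weight $y\cdot0$, for the group $\GL_n^\cJ$ (\cite[II.9]{Jan}).
Thus $\ell_{t_\omega w}=e^{p\omega}\ch L(w\cdot0)$ for $w$ restricted, and
\[
\zeta_y=e^{y\cdot0}\prod_{\alpha\in\Phi^+}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}=e^{y\cdot0-(p-1)\eta}\ch L((p-1)\eta).
\]
By strong linkage, $\zeta_y-\ell_y$ is a sum of characters $\ell_x$ with $x\uparrow y$ and $x\neq y$.

For bounded $y$, let $\tau_y$ be the tame type with associated element $t_{-\eta}y$.
From now on $\lambda$ denotes a dominant weight in a fixed finite subset of the root lattice.
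We write $V(\lambda)$ for the algebraic representation of highest weight $\lambda$, and $a_{\lambda,\kappa}$ for the multiplicity of its weight $\kappa$.

\begin{lem}\label{lem:jantzen}
Let $y$ be bounded.
\begin{enumerate}
\item The linear map $\ell_x\mapsto[\sigma(x)]$ sends $\zeta_y$ to the class of the reduction of $\sigma(\tau_y)$.
It sends $\sum_\kappa a_{\lambda,\kappa}\zeta_{t_\kappa y}$ to the class of the reduction of $\sigma(\tau_y)\otimes V(\lambda)$.
\item For every bounded $x$ there is $\nu$ in the root lattice such that $t_\nu y$ is bounded and $\ell_x$ occurs in $\zeta_{t_\nu y}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\zeta_{t_\eta}=\sum_{\nu,w}d_{\nu,w}\ell_{t_\nu w}$, where $w$ runs over the restricted elements modulo central translations.
In our notation, Jantzen's generic decomposition formula (\cite[Proposition 10.1.2]{GHS}) says that the reduction of $R_s(\mu)$ has class $\sum d_{\nu,w}[\sigma(t_{\mu+s\nu}w)]$.
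The characters of $L(w\cdot0)$ and $L((p-1)\eta)$ are $W$-invariant, so
\begin{equation}\label{eqn:transport}
\sum_{\nu,w}d_{\nu,w}\,\ell_{t_{\mu+s\nu}w}=e^{p\mu}s(\zeta_{t_\eta})=e^{p\mu+s\eta}\ch L((p-1)\eta)=\zeta_{t_\eta t_\mu s}.
\end{equation}
This proves the first assertion of (1).
The second follows from the identity of Brauer characters $R_s(\mu)\otimes V(\lambda)=\sum_\kappa a_{\lambda,\kappa}R_s(\mu+\kappa)$.

By (\ref{eqn:transport}), the same restricted elements $w$ appear in all the $\zeta_y$.
Since $\ell_x$ occurs in $\zeta_x$, some translate $\ell_{t_{-\nu}x}$ occurs in $\zeta_y$.
As $x$ and $y$ lie in the same coset of $W_a$, the weight $\nu$ is in the root lattice. This gives (2).
\end{proof}

In each embedding, $\Fl$ parametrizes complete chains of lattices $L_0\supset\dots\supset L_n=vL_0$ in $\F(\!(v)\!)^n$.
Let $\Fl^\nabla\subset\Fl$ be the locus where all these lattices are stable under $v^2\frac{d}{dv}$.
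Let $R_{\rhobar}$ be the framed deformation ring of $\rhobar$. Let $R(\lambda,y)$ be its potentially crystalline quotient of Hodge--Tate weights $\lambda+\eta$ and type $\tau_y$.
Let $R_x$ be the reduced quotient of $R_{\rhobar}$ cut out by the component of the Emerton--Gee stack labelled by $\sigma(x)$.
The following theorem collects what we use about the local models of \cite{MLM}.

\begin{thm}[Le--Le Hung--Levin--Morra]\label{thm:MLM}
Let $x=t_\omega w$ and $y$ be bounded.
\begin{enumerate}
\item For each $u\in W$, the intersection of $t_\omega uIw_0wI/I$ with $\Fl^\nabla$ is an affine space of dimension $\#\Phi^+$. Its closure $C_x$ is independent of $u$.
\item The ring $R_x$ is nonzero if and only if $z\in C_x$. In this case a power series ring over $R_x$ is isomorphic to a power series ring over $\widehat{\cO}_{C_x,z}$.
\item The local model of type $(\lambda+\eta,\tau_y)$ is a flat projective $\cO$-scheme with a $T$-action, whose special fibre lies in $\Fl$.
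Its generic fibre is equivariantly the flag variety $\cB^\cJ$, and the fixed point $u$ specializes to $t_{u(\lambda+\eta)}$.
\item Let $Y(\lambda,y)$ be the cycle of this special fibre, translated by $t_{-\eta}y$.
It is an effective sum of varieties $C_x$ for which $\ell_x$ occurs in $\sum_\kappa a_{\lambda,\kappa}\zeta_{t_\kappa y}$.
\item The ring $R(\lambda,y)$ is zero or a domain. The cycle of $R(\lambda,y)/p$ is the image of $Y(\lambda,y)$ under the linear map $\iota:[C_x]\mapsto[\Spec R_x]$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is \cite[Theorem 4.2.4 and \S4.3]{MLM}, and (3) is in \cite[\S4.1]{MLM}.
Parts (2) and (4) are \cite[Theorems 4.6.2 and 7.4.2]{MLM}, the tame representation $\rhobar$ corresponding to the fixed point $z$.
Part (5) is \cite[Theorem 7.3.2]{MLM}.
The local model diagram there is canonical modulo $p$ and restricts to the diagrams of \cite[Theorem 7.4.2]{MLM}, so it matches the labelled components together with their multiplicities.
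\end{proof}

Since $C_x\subset t_\omega X_w$, every fixed point $y$ of $C_x$ satisfies $y\uparrow x$.
For a linear combination $\psi$ of the $\ell_x$, define integers $\mult_y(\psi)$ by
\[
\psi\prod_{\alpha\in\Phi^+}(1-e^{-\alpha})=\sum_{y\in\tW}\mult_y(\psi)\,e^{y\cdot0}.
\]
Lusztig's character formula holds for large $p$ by \cite{AJS}.
Since Kazhdan--Lusztig polynomials compute the stalks of $\IC_{X_w}$, it says that
\begin{equation}\label{eqn:lusztig}
\mult_{t_\omega y}(\ell_{t_\omega w})=\sgn(w)\sgn(y)\,\chi_y(X_w).
\end{equation}
In particular $\mult_y(\ell_x)=0$ unless $y\uparrow x$.

\begin{lem}\label{lem:loc}
\begin{enumerate}
\item Let $\Theta\subset\tW$ be upward closed for $\uparrow$, and let $D=\sum n_x[C_x]$ with $x$ bounded. If $\mult_y(D)=0$ for all $y\in\Theta$, then $n_x=0$ for all $x\in\Theta$.
\item For bounded $y$ and all $y'\in\tW$, we have $\mult_{y'}(Y(0,y))=\mult_{y'}(\zeta_y)$.
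\item For bounded $y$, we have $Y(\lambda,y)=\sum_\kappa a_{\lambda,\kappa}Y(0,t_\kappa y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Theorem \ref{thm:MLM}(1) with $u=w_0$ shows that $x$ is a smooth point of $C_x$. So $\mult_x(C_x)\neq0$.
If $x\in\Theta$ is maximal with $n_x\neq0$, then $\mult_x(D)=n_x\mult_x(C_x)\neq0$. This proves (1).

The flag variety has $\mult_u=\sgn(u)$, and specialization of equivariant cycles commutes with pushforward from the fixed locus.
Translation by $t_\mu s$ applies $s$ to all weights, and $s\beta=\sgn(s)\beta$.
By Theorem \ref{thm:MLM}(3), the number $\mult_{y'}(Y(\lambda,y))$ is therefore $\sgn(u)$ if $y'=t_{u(\lambda+\eta)-\eta}y$ with $u\in W$, and is zero otherwise.
By Weyl's character formula, the same holds for $\mult_{y'}(\sum_\kappa a_{\lambda,\kappa}\zeta_{t_\kappa y})$.
This gives (2). Part (3) then follows from (1) with $\Theta=\tW$.
\end{proof}

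The next proposition is the link with Section \ref{sec:conormal}.

\begin{prop}\label{prop:chart}
Let $x=t_\omega w$ be bounded, with $w$ small, and let $y$ be a fixed point of $X_w$.
There are a product $S$ of orbit closures as in Section \ref{sec:conormal} and a fixed point $u\in S$ with the following properties.
\begin{enumerate}
\item A neighbourhood of $y$ in $X_w$ is the product of $S$ with an affine space, with $y$ lying over $u$.
\item A $T$-stable neighbourhood of $t_\omega y$ in $C_x$ is equivariantly isomorphic to $\Lambda_S$, with $t_\omega y$ corresponding to $(u,0)$.
\item The numbers $\operatorname{codim}S$ and $\sgn(u)\sgn(y)$ do not depend on $y$.
\end{enumerate}
Conversely, every pair $(S,u)$ in which no factor of $S$ equals $\cB$ arises from a small $w$ and a fixed point $y\in X_w$.
\end{prop}
\begin{proof}
We may work in one embedding. Put $\varpi_b=(1^b,0^{n-b})$.
Choose $c=(c_1,\dots,c_n)\in w(A_0)$, and let $b\leq n-1$ be maximal with $c_1-c_b<1$.
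As $c_1-c_n<2$, we also have $c_{b+1}-c_n<1$.
Hence all differences of coordinates of $c-\varpi_b$ lie in $(-1,1)$, which means that $c-\varpi_b\in W(A_0)$.
Right multiplication by the stabilizer of $A_0$ only renumbers lattice chains, and multiplies all the signs $\sgn(y)$ by a constant.
So we may assume that $w\in t_{\varpi_b}W$.
With $\mathcal{L}=\F[\![v]\!]^n$, we then have
\[
X_w\subset\cY=\{L_\bullet:\ v\mathcal{L}\subset L_0\subset\mathcal{L},\ \dim\mathcal{L}/L_0=b\}.
\]

Let $H\subset\{1,\dots,n\}$ have $b$ elements and indicator function $1_H$, and put $L_H=v^{1_H}\mathcal{L}$.
The space $V=L_H/vL_H$ has basis $f_i=v^{1_H(i)}e_i$. Let $E=v\mathcal{L}/vL_H$, the span of the $f_i$ with $i\in H$.
Let $\phi$ run over the constant matrices whose entry $\phi_{ai}$ vanishes unless $a\in H$ and $i\notin H$.
A flag in $V$ defines a chain starting at $L_H$, to which we apply $1+\phi$.
This gives a $T$-equivariant open immersion $\{\phi\}\times\cB\to\cY$.
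It sends $(0,u)$ to $t_{1_H}u$, and every fixed point of $\cY$ has this form for some $H$.
The stabilizer of $L_H$ in $L^+\GL_n$ acts on $V$ through the full stabilizer $Q$ of $E$.
So the $L^+\GL_n$-orbit of $w$ meets the chart in $\{\phi\}\times S^\circ$ for a $Q$-orbit $S^\circ$. Let $S$ be the closure of $S^\circ$.
The charts are permuted by $W$. This proves (1), over any field, and (3).

A chain $t_\omega L_\bullet$ lies in $\Fl^\nabla$ if and only if $L_\bullet$ is stable under $\partial=v^2\frac{d}{dv}+v\omega$, where $\omega$ is viewed as a diagonal matrix.
Since $\phi^2=\phi\omega\phi=0$, we have
\[
(1+\phi)^{-1}\partial(1+\phi)=\partial+v[\omega,\phi].
\]
This operator preserves $L_H$ and $vL_H$, and $\partial L_H\subset vL_H$.
It therefore induces on $V$ the element $\xi\in\fn$ with entries
\[
\xi_{ai}=(\omega_a-\omega_i)\phi_{ai}.
\]
By genericity, $\phi\mapsto\xi$ is a $T$-equivariant isomorphism onto $\fn$.
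The $\partial$-stable chains in the chart thus form the variety $\mathcal{Z}$ of (\ref{eqn:moment}). Those in the orbit of $w$ form the conormal bundle of $S^\circ$.
The orbit of $w$ is the union of the open sets $u'Iw_0wI/I$ for $u'\in W$.
By Theorem \ref{thm:MLM}(1), $t_{-\omega}C_x$ is then the closure of the set of $\partial$-stable chains in this orbit. This proves (2).

Finally, every $Q$-orbit comes from a dominant $w\in t_{\varpi_b}W$.
For $c\in w(A_0)$ we have $c_1-c_n<2$, and $c_i-c_{i+1}<1$ for $i\neq b$.
If $c_b-c_{b+1}>1$, then $c-\varpi_b$ is dominant and $w=t_{\varpi_b}$, which gives the dense orbit.
In every other case $w$ is small.
\end{proof}

\begin{corr}\label{corr:match}
Let $x=t_\omega w$ be bounded, with $w$ small.
Then $C_x$ contains every fixed point of $t_\omega X_w$.
There is a sign $\epsilon$ such that $\mult_y(\ell_x)=\epsilon\,\mult_y(C_x)$ for all $y\in\tW$.
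\end{corr}
\begin{proof}
Both sides vanish outside $t_\omega X_w$.
At the other points, combine Proposition \ref{prop:chart} with Proposition \ref{prop:known}(2) and (\ref{eqn:lusztig}).
\end{proof}

\section{Patched modules of small weights}\label{sec:local}

In this section we determine the patched modules of small weights from the axioms alone.
Let $R_\infty$ be a power series ring over $R_{\rhobar}$.
Write $R_\infty(\lambda,y)$ and $R_{\infty,x}$ for the base changes of $R(\lambda,y)$ and $R_x$. We let $\iota$ take values in cycles on $\Spec R_\infty$.
Let $d$ be the common dimension of the nonzero rings $R_\infty(\lambda,y)/p$, and write $Z(-)$ for the $d$-dimensional cycle of a module.

\begin{defin}\label{defin:patching}
A \emph{self-dual minimal patching functor} is an exact functor $M_\infty$, from continuous representations of $K$ on finite $\cO$-modules to finite $R_\infty$-modules, with the following properties.
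\begin{enumerate}
\item If $\sigma^\circ$ is a lattice in $\sigma(\tau_y)\otimes V(\lambda)$, then $M_\infty(\sigma^\circ)$ is zero or a maximal Cohen--Macaulay $R_\infty(\lambda,y)$-module of generic rank at most one.
\item For every Serre weight $\sigma$, the module $M_\infty(\sigma)$ is zero or Cohen--Macaulay of dimension $d$. It is isomorphic to its Cohen--Macaulay dual.
\item There is a weight $\sigma\in W^?$ with $M_\infty(\sigma)\neq0$.
\end{enumerate}
\end{defin}

Fix such a functor.
By exactness, $\ell_x\mapsto Z(M_\infty(\sigma(x)))$ extends to a linear map $\mathbf{z}$ on the span of the $\ell_x$ with $x$ bounded, which computes the cycles of reductions of lattices through Lemma \ref{lem:jantzen}(1).

\begin{lem}\label{lem:types}
For bounded $y$ we have $\mathbf{z}(\zeta_y)=\iota(Y(0,y))$.
Moreover, $\iota([C_y])$ and $\mathbf{z}(\ell_y)$ vanish unless $z\uparrow y$.
\end{lem}
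\begin{proof}
Let $\sigma^\circ$ be a lattice in $\sigma(\tau_y)\otimes V(\lambda)$.
By Theorem \ref{thm:MLM}(5), the module $M_\infty(\sigma^\circ)$ is zero or of rank one over a domain.
Hence
\begin{equation}\label{eqn:delta}
\sum_\kappa a_{\lambda,\kappa}\,\mathbf{z}(\zeta_{t_\kappa y})=\delta(\lambda,y)\,\iota(Y(\lambda,y)),
\end{equation}
where $\delta(\lambda,y)$ is $0$ if $M_\infty(\sigma^\circ)=0$ and is $1$ otherwise.

Choose $\sigma(x_0)\in W^?$ with $M_\infty(\sigma(x_0))\neq0$.
By Lemma \ref{lem:jantzen}(2), $\ell_{x_0}$ occurs in $\zeta_{t_\nu y}$ for some $\nu$ in the root lattice.
Let $\lambda$ be the dominant conjugate of $\nu$.
Then $a_{\lambda,\nu}>0$, so $\delta(\lambda,y)=1$.
We expand the left side of (\ref{eqn:delta}) by the case $\lambda=0$ of the same formula, and the right side by Lemma \ref{lem:loc}(3). This gives
\[
\sum_\kappa a_{\lambda,\kappa}\big(1-\delta(0,t_\kappa y)\big)\,\iota(Y(0,t_\kappa y))=0.
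\]
Every term is effective, and so every term vanishes.
Since $a_{\lambda,0}>0$, the term $\kappa=0$ gives the first assertion.

If $\iota([C_x])\neq0$, then $z\in C_x$, and so $z\uparrow x$.
The components $C_x$ of $Y(0,y)$ satisfy $x\uparrow y$. Thus $\mathbf{z}(\zeta_y)=0$ unless $z\uparrow y$.
As $\ell_y$ occurs in $\zeta_y$ and the cycles are effective, the same holds for $\mathbf{z}(\ell_y)$.
\end{proof}

\begin{prop}\label{prop:cycle}
If $\sigma(x)\in W^?$ is small, then $Z(M_\infty(\sigma(x)))=[\Spec R_{\infty,x}]\neq0$.
\end{prop}
\begin{proof}
Let $\Theta=\{y:z\uparrow y\}$.
The interval between $z$ and $x$ is finite, so by unitriangularity there are integers $c_y$ and $c'_y$ with
\[
\ell_x=\sum_{z\uparrow y\uparrow x}c_y\zeta_y+\sum_{y\notin\Theta}c'_y\ell_y.
\]
Only bounded elements occur.
Put $D=\sum c_yY(0,y)$. Then $\mathbf{z}(\ell_x)=\iota(D)$ by Lemma \ref{lem:types}.

Let $y'\in\Theta$. Then $\mult_{y'}(\ell_y)=0$ for all $y\notin\Theta$.
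So Lemma \ref{lem:loc}(2) and Corollary \ref{corr:match} give
\[
\mult_{y'}(D)=\mult_{y'}(\ell_x)=\epsilon\,\mult_{y'}(C_x).
\]
By Lemma \ref{lem:loc}(1), the cycle $D-\epsilon[C_x]$ involves only components $C_y$ with $y\notin\Theta$, and $\iota$ kills these.
Hence $\mathbf{z}(\ell_x)=\epsilon[\Spec R_{\infty,x}]$.
By (\ref{eqn:weights}) and Corollary \ref{corr:match} we have $z\in C_x$, so $R_{\infty,x}\neq0$.
Since $\mathbf{z}(\ell_x)$ is effective, $\epsilon=1$.
\end{proof}

\begin{thm}\label{thm:local}
Let $\rhobar$ be tame and sufficiently generic, and let $M_\infty$ be a self-dual minimal patching functor.
Let $\sigma=\sigma(t_\omega w)\in W^?$ be small, and let $(S,u)$ be attached to $y=t_{-\omega}z$ by Proposition \ref{prop:chart}.
After extending scalars to $k$ and adding power series variables, $M_\infty(\sigma)$ becomes isomorphic to the completion of $\cG_k$ at $(u,0)$.
In particular, the minimal number of generators of $M_\infty(\sigma)$ is $g(X_w,y)$.
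\end{thm}
\begin{proof}
Put $x=t_\omega w$.
The module $M_\infty(\sigma)$ is Cohen--Macaulay, so it embeds into the sum of its localizations at its minimal primes.
By Proposition \ref{prop:cycle}, these are the minimal primes of the reduced ring $R_{\infty,x}$, and each localization has length one.
So $M_\infty(\sigma)$ is a self-dual maximal Cohen--Macaulay $R_{\infty,x}$-module of rank one.
By Theorem \ref{thm:MLM}(2) and Proposition \ref{prop:chart}(2), a power series ring over $R_{\infty,x}\widehat{\otimes}_\F k$ is a ring $B$ as in Proposition \ref{prop:unique}.
This base change preserves the properties just listed and the number of generators.
We conclude by Proposition \ref{prop:unique}, since $g(S,u)=g(X_w,y)$ by Proposition \ref{prop:chart}(1).
\end{proof}

\section{Global applications}\label{sec:global}

In this section we check that Taylor--Wiles patching gives a self-dual functor, and we prove the results of the introduction.

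Let $F/F^+$ and $p$ be as in the introduction.
Let $G$ be the unitary group over $\cO_{F^+}$ of the standard Hermitian form, so that
\[
G(R)=\{g\in\GL_n(\cO_F\otimes_{\cO_{F^+}}R):\ g\,{}^t\overline{g}=1\}.
\]
It is reductive because $F/F^+$ is unramified at the finite places, and it is compact at infinity.
Complex conjugation defines an automorphism $\theta$ of $G$.
At a split place, where $G$ is identified with $\GL_n$, we have $\theta(g)={}^tg^{-1}$.
Put $U^p=\prod_{v\nmid p}G(\cO_v)$.
Let $\m$ be the maximal ideal attached to $\rbar$ in the algebra of spherical Hecke operators at the split places away from $p$. We set
\[
\pi=C^\infty\big(G(F^+)\backslash G(\bA_{F^+}^\infty)/U^p,\F\big)[\m].
\]
We assume the following:
\begin{enumerate}
\item[(i)] $\pi\neq0$;
\item[(ii)] $\rbar(G_{F(\zeta_p)})$ is adequate in the sense of \cite{Tho};
\item[(iii)] $\rhobar$ is tame and sufficiently generic.
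\end{enumerate}
Such data exist with any prescribed sufficiently generic tame representation at the places above $p$, by \cite[Corollary A.7]{EG}.

Since $[F(\zeta_p):F]=p-1>n$, the group $G(F^+)$ has no element of order $p$.
For a compact open subgroup $U$, the finite groups $\Gamma_g=G(F^+)\cap gUg^{-1}$ therefore have order prime to $p$.
So no auxiliary level structure is needed.

\begin{prop}\label{prop:patching}
There is a self-dual minimal patching functor $M_\infty$ such that $M_\infty(\sigma)\otimes_{R_\infty}\F$ is dual to $\Hom_K(\sigma,\pi)$ for every Serre weight $\sigma$.
\end{prop}
\begin{proof}
We use the usual construction (\cite[\S4]{EG}, \cite[\S2]{CEGGPS}, \cite[Appendix A]{MLM}) with the Taylor--Wiles primes of \cite{Tho}.
There is no ramification away from $p$, so $R_\infty$ is a power series ring over $R_{\rhobar}$.
The construction gives exactness, the Cohen--Macaulay properties, and the description of the fibre at the maximal ideal.
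The bound on the rank follows from automorphic multiplicity one for $G$ (\cite[Th\'eor\`emes 5.4 and 5.9]{Lab}), as in \cite[Lemma 4.18]{CEGGPS}.
By (i), some weight occurs in the socle of $\pi$. It lies in $W^?$ by \cite[Theorem 9.1.6]{MLM}.
It remains to prove self-duality.

Let $\mathcal{Q}$ be a set of Taylor--Wiles primes, with level $U=U_1(\mathcal{Q})$ and group of diamond operators $\Delta$.
At $v\in\mathcal{Q}$, the group $U_v$ lies in a standard parahoric subgroup with blocks of sizes $n-m_v$ and $m_v$.
It is the kernel of the determinant of the second block, taken in the maximal $p$-quotient of the multiplicative group of the residue field.
Let $\gamma\in G(\bA_{F^+}^\infty)$ have component $\operatorname{diag}(1_{n-m_v},\varpi_v1_{m_v})$ at each $v\in\mathcal{Q}$, where $\varpi_v$ is a uniformizer, and component $1$ elsewhere.
The automorphism $g\mapsto\gamma\theta(g)\gamma^{-1}$ preserves $U$, and it inverts diagonal matrices at split places.

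The twist of a Serre weight by $\theta$ is its dual.
So $\sigma^\vee$ has a perfect bilinear form with $(ga,\theta(g)b)=(a,b)$ for $g\in K$.
On the space $S(U,\sigma^\vee)$ of automorphic forms of level $U$ with values in $\sigma^\vee$, we obtain a perfect pairing
\[
\langle f_1,f_2\rangle=\sum_{g\in G(F^+)\backslash G(\bA_{F^+}^\infty)/U}\frac{1}{\#\Gamma_g}\,\big(f_1(g),f_2(\theta(g)\gamma^{-1})\big).
\]
For $a$ trivial at $p$, the adjoint of $[UaU]$ is $[U\gamma\theta(a)^{-1}\gamma^{-1}U]$.
Hence every double coset of a diagonal matrix at a split place away from $p$ is self-adjoint.
This includes the spherical Hecke operators, the diamond operators, and the operators at $\mathcal{Q}$ used to define the projectors in \cite[\S5]{Tho}.

The module $M_{\mathcal{Q}}$ which is patched is the dual of a simultaneous generalized eigenspace of these commuting operators.
The global deformation ring acts on it through the spherical Hecke algebra.
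Thus
\[
M_{\mathcal{Q}}\cong\Hom_\F(M_{\mathcal{Q}},\F)\cong\Hom_{\F[\Delta]}(M_{\mathcal{Q}},\F[\Delta]),
\]
compatibly with the deformation ring and with $\Delta$.
Moreover $M_{\mathcal{Q}}$ is free over $\F[\Delta]$, so this duality is compatible with base change.

Let $S_\infty$ be the power series ring over $\F$ in the diamond and framing variables.
It acts on $M_\infty(\sigma)$ through $R_\infty$, and $M_\infty(\sigma)$ is finite free over it.
For an open ideal $\mathfrak{a}\subset S_\infty$, the module $M_\infty(\sigma)/\mathfrak{a}$ is obtained from some $M_{\mathcal{Q}}$ by adding framing variables and reducing modulo $\mathfrak{a}$.
So the set of isomorphisms
\[
M_\infty(\sigma)/\mathfrak{a}\cong\Hom_{S_\infty}(M_\infty(\sigma),S_\infty)/\mathfrak{a}
\]
which are linear over $R_\infty$ and $S_\infty$ is finite and nonempty.
The inverse limit of these sets is nonempty.
Hence $M_\infty(\sigma)$ is isomorphic to $\Hom_{S_\infty}(M_\infty(\sigma),S_\infty)$, which is its Cohen--Macaulay dual.
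\end{proof}

\begin{thm}\label{thm:main}
Assume \emph{(i)--(iii)}, and let $\sigma=\sigma(t_\omega w)\in W^?$ be small. Then
\[
\dim_\F\Hom_K(\sigma,\pi)=g(X_w,t_{-\omega}z)=\prod_{j\in\cJ}g(X_{w_j},t_{-\omega_j}z_j).
\]
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:local} to the functor of Proposition \ref{prop:patching}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corr:intro}]
Put $a=r+s$ and $b=r+s+t$, so that $a+b\leq n$. Fix subspaces $V_b\subset V_{a+b}\subset\bC^n$ of the indicated dimensions.
The $b$-planes $E\subset V_{a+b}$ with $\dim(E\cap V_b)\geq b-r$ form a proper Schubert subvariety of the Grassmannian.
Near $V_b$ it is the variety of $a\times b$ matrices of rank at most $r$.
By Propositions \ref{prop:chart} and \ref{prop:det}, in any one embedding there are a small $w_j$ and a fixed point $y_j\in X_{w_j}$ with $g(X_{w_j},y_j)=\PP(r,s,t)$.
The choice $w_j=y_j=1$ gives the value $1$.

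Make one of these choices in each embedding, and put $\omega=zy^{-1}(0)$.
Then $t_{-\omega}z\in Wy$, and $X_w$ is stable under $W$.
So $\sigma(t_\omega w)$ lies in $W^?$ by (\ref{eqn:weights}). By Theorem \ref{thm:main}, its multiplicity is $\prod_jg(X_{w_j},y_j)$.
This gives the first assertion.
The others follow because $\PP(1,1,t)=t+1$, and because each of the $m^2$ factors of $\PP(m,m,m)$ is at least $3/2$.
\end{proof}

\end{document}
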